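\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\1}{\mathbf{1}}
\newcommand{\lf}{\mathrm{LF}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\No}{\mathcal{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Lipschitz free spaces on $n$ points are\\ logarithmically close to $\ell_1^{n-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two results are proved for an arbitrary $n$-point metric space $M$.

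(1) For every $k<n$, the identity of $\ell_1^k$ factors through the Lipschitz free space on $M$ with constant $O(\log\frac{2n}{n-k})$. This order is optimal for all $n$ and $k$. It extends to every dimension the half-dimensional theorem of Dilworth, Kutzarova and Ostrovskii.

(2) In particular, the Banach--Mazur distance from the Lipschitz free space on $M$ to $\ell_1^{n-1}$ is $O(\log n)$. This solves a problem of the same authors. The previous bound was $O(n^{2/3})$.

The method has two main features. (a) The basis consists of electrical flows in a network whose conductances are supplied by Brouwer's theorem. (b) The vertices of the network are grounded gradually, in only $O(n)$ steps, and the resulting redundancy is absorbed by a large $\ell_1$-summand of the space itself.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Definitions and notation}

Let $(M,d)$ be a finite metric space. The \emph{Lipschitz free space} $\lf(M)$, also called the transportation cost space, consists of the functions $\zeta:M\to\R$ with sum zero. Its norm is
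\[
\|\zeta\|=\min\Big\{\sum_i|a_i|\,d(x_i,y_i):\ \zeta=\sum_i a_i(\1_{x_i}-\1_{y_i})\Big\}.
\]
Thus $\dim\lf(M)=|M|-1$, and the norm of a linear operator $T$ on $\lf(M)$ is the maximum of $\|T(\1_x-\1_y)\|/d(x,y)$ over $x\ne y$. See \cite{Wea18} for background.

\begin{definition}
For a normed space $X$ and $1\le k\le\dim X$, let $\gamma_k(X)$ be the infimum of $\|A\|\|B\|$ over all operators $A:\ell_1^k\to X$ and $B:X\to\ell_1^k$ with $BA=\Id$.
\end{definition}

For such a pair, the range of $A$ is $\|A\|\|B\|$-isomorphic to $\ell_1^k$, and $AB$ is a projection onto it of norm at most $\|A\|\|B\|$. So $\gamma_k$ controls the isomorphism constant and the projection constant together. It is nondecreasing in $k$, and for $k=\dim X$ it equals the Banach--Mazur distance $d_{BM}(X,\ell_1^k)$.

The letter $C$ denotes positive absolute constants, which may change from line to line.

\subsection{Earlier work}

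Dilworth, Kutzarova and Ostrovskii \cite[Theorem 3.1]{DKO20} proved that for $|M|=n$ the space $\lf(M)$ has a $2$-complemented subspace which is $2$-isomorphic to $\ell_1^{\lfloor n/2\rfloor}$. Khan, Mim and Ostrovskii \cite{KMO20} reduced both constants to $1$. Less was known above half of the dimension. For unweighted graphs, \cite[Corollary 3.5]{DKO20} reaches dimension $(1-\ep)n$ with constants $O(1/\ep)$.

At the top dimension, \cite[Problem 3.8]{DKO20} asks how large $d_{BM}(\lf(M),\ell_1^{n-1})$ can be. That paper gives the bound $O(n^{8/11})$ for unweighted graphs. The best earlier bound for all $M$ that we know is $O(n^{2/3})$, which Friedland, Naor and Youssef \cite{FNY26} proved for arbitrary normed spaces. Logarithmic upper bounds were known for particular families, such as diamond graphs \cite{DKO20} and Laakso graphs (Medina and Tresch \cite{MT25}, answering a question of \cite{DKO21}). Families with bounded distance appear in \cite{MT25,AM26}.

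Known lower bounds are logarithmic. They come from expanders \cite{LLR95} and, by work of Gartland and Ostrovskii \cite{GO26}, from planar grids and recursive families of graphs. The latter sharpens the second main result of \cite{DKO20}.

It is also known that $\lf(M)$ \emph{embeds} into $\ell_1$ with distortion $O(\log n)$ \cite{Cha02,IT03,FRT04}. That embedding is an average over many trees, and its range is a proper subspace of a larger $\ell_1^N$. It does not provide a basis of $\lf(M)$, which is what a bound on the Banach--Mazur distance requires.

\subsection{Overview}

\begin{enumerate}
\item[{\bf 1.}] Theorem \ref{T:main} shows that the largest value of $\gamma_k(\lf(M))$ over $n$-point spaces is of order $\ln\frac{2n}{n-k}$, for all $1\le k<n$. For $k\le n/2$ this adds nothing to \cite{DKO20,KMO20}. For $k=(1-\ep)n$ it gives constants $O(\log(2/\ep))$ in every metric space. For $k=n-1$ it solves \cite[Problem 3.8]{DKO20}.

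\item[{\bf 2.}] The upper bound follows from Theorem \ref{T:local}, in which the number of points of $M$ is replaced by the number of points in certain balls. Section \ref{S:proof} proves this theorem.

\item[{\bf 3.}] Section \ref{S:cons} combines our bound with \cite{GO26} to find the order of the Banach--Mazur distance for all the recursive families of \cite{DKO20}.
\end{enumerate}

Several ideas are borrowed. Lemma \ref{L:half} uses the spanning tree argument of \cite[Theorem 3.1]{DKO20}. Schild, Rao and Srivastava \cite{SRS18} bounded the average length of electrical flows by eliminating vertices one at a time. Goranci, Henzinger, R\"acke, Sachdeva and Sricharan \cite{GHRSS23} turned such average bounds into worst-case bounds by varying the conductances. They obtain a convex combination of routings, whereas we need a single basis and therefore use a fixed point.

Bounding gradients of heat kernels by entropy is a known technique; see \cite{BDKY15}. To our recollection, Gurel-Gurevich, Nachmias and Sachdeva \cite{GNS26} used it to obtain the sharp logarithmic form of the estimate in \cite{SRS18}. Our Lemma \ref{L:entropy} is a localized version of that idea, with exponential weights in the spirit of \cite{Dav87}. Bounds depending on the cardinality of neighborhoods appear in the local embeddings of \cite{ABN07}. The vectors in Lemma \ref{L:complete} come from the innovations representation of linear filtering \cite{Kai68}. Everything needed from these sources is proved below.

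\section{Complemented copies of $\ell_1^k$ of every dimension}\label{S:main}

\begin{theorem}\label{T:main}
There is an absolute constant $C$ such that the following hold for all integers $1\le k<n$.
\begin{enumerate}
\item[{\rm(a)}] Every $n$-point metric space $M$ satisfies $\gamma_k(\lf(M))\le C\ln\frac{2n}{n-k}$.
\item[{\rm(b)}] Some $n$-point metric space $M$ satisfies $\gamma_k(\lf(M))\ge C^{-1}\ln\frac{2n}{n-k}$.
\end{enumerate}
\end{theorem}

The choices $k=\lfloor(1-\ep)n\rfloor$ and $k=n-1$ give the next statement.

\begin{corollary}\label{C:main}
Let $M$ have $n\ge2$ points. For $0<\ep<1$, the space $\lf(M)$ has a $C\ln(2/\ep)$-complemented subspace which is $C\ln(2/\ep)$-isomorphic to $\ell_1^{\lfloor(1-\ep)n\rfloor}$. Moreover,
\[
d_{BM}(\lf(M),\ell_1^{n-1})\le C\ln n,
\]
and the order of this bound cannot be improved.
\end{corollary}

We deduce part (a) from a result about spaces with a base point.

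\begin{definition}
A metric space $M$ with base point $O$ is \emph{$K$-sparse} if for every $x\ne O$ the ball $\{y: d(x,y)<d(x,O)/2\}$ has at most $K$ points.
\end{definition}

\begin{theorem}\label{T:local}
If $K\ge3$ and $M$ is a finite $K$-sparse space with at least two points, then $d_{BM}(\lf(M),\ell_1^{|M|-1})\le C\ln K$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:main}{\rm(a)}]
Put $K=\lceil n/(n-k)\rceil\le n$. Let $r_x$ be the least radius for which the closed ball about $x$ has at least $K$ points. Scan these balls in order of nondecreasing radius, and select a ball if it misses all those selected before. The set $S$ of selected centers satisfies $|S|\le n/K\le n-k$, and $d(x,S)\le2r_x$ for all $x$.

Collapse $S$ to a base point $O$. The resulting space $M/S$ has the metric
\[
\hat d(x,O)=d(x,S),\qquad \hat d(x,y)=\min\{d(x,y),\,d(x,S)+d(y,S)\}.
\]
If $\hat d(x,y)<\hat d(x,O)/2$, then $d(x,y)=\hat d(x,y)<r_x$. Hence $M/S$ is $K$-sparse. Its free space has dimension $k'=n-|S|\ge k$. Theorem \ref{T:local} gives an isomorphism $T:\ell_1^{k'}\to\lf(M/S)$ with $\|T\|\le1$ and $\|T^{-1}\|\le C\ln\max\{K,3\}$.

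The natural map $Q:\lf(M)\to\lf(M/S)$ has norm at most $1$. Each $\1_x-\1_y$ has a preimage of norm at most $\hat d(x,y)$, so every vector has a preimage of the same norm. Lifting the images of the unit vectors, we obtain $A:\ell_1^{k'}\to\lf(M)$ with $\|A\|\le1$ and $QA=T$. Taking $B=T^{-1}Q$ shows that $\gamma_k\le\gamma_{k'}\le C\ln\frac{2n}{n-k}$.
\end{proof}

For part (b) we use the distortion of expanders.

\begin{fact}[\cite{LLR95}]\label{F:exp}
For every $h\ge2$ there is an $h$-point metric space $H$ all of whose embeddings into $\ell_1$ have distortion at least $C^{-1}\ln h$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{T:main}{\rm(b)}]
Put $u=n/(n-k)$, $h=\lceil\sqrt u\,\rceil$ and $t=\lfloor\frac{n-1}{h-1}\rfloor$. Then $2\le h\le n$ and $t\ge n/(4\sqrt u)$. Form an $n$-point space $M$ by gluing, at one common point, $t$ copies of $H$ and the necessary number of two-point spaces. Distances between different pieces are measured through the common point. Then $\lf(M)$ is the $\ell_1$-sum of the free spaces of the pieces. Let $P_1,\dots,P_t$ be the coordinate projections onto the copies of $\lf(H)$.

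Suppose that $BA=\Id$ on $\ell_1^k$ and $D=\|A\|\|B\|$, so $D\ge1$. The projection $Q=\Id-AB$ has rank less than $n-k$ and norm at most $2D$. An Auerbach basis of its range gives $Q=\sum_j x_j^*\otimes x_j$, with fewer than $n-k$ terms, $\|x_j\|=1$ and $\|x_j^*\|\le2D$. Hence
\[
\sum_{i=1}^t\|P_iQP_i\|\le\sum_j\|x_j^*\|\sum_{i=1}^t\|P_ix_j\|\le2D(n-k).
\]
If the right side exceeds $t/2$, then $D\ge\sqrt u/16$. Otherwise $\|P_iQP_i\|\le1/2$ for some $i$. For $x$ in the range of $P_i$ we then have
\[
\|A\|\|Bx\|\ge\|P_i(x-Qx)\|\ge\|x\|/2.
\]
So $\lf(H)$, which contains $H$ isometrically, embeds into $\ell_1^k$ with distortion at most $2D$. Fact \ref{F:exp} gives $2D\ge C^{-1}\ln h$. In both cases $D\ge C^{-1}\ln(2u)$.
\end{proof}

\section{Proof for sparse spaces}\label{S:proof}

In this section $M$ is $K$-sparse, $K\ge 3$, and
\[
V=M\setminus\{O\},\qquad n=|V|\ge1,\qquad \lambda=\ln K>1 .
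\]
Functions on $V$ are extended by $f(O)=0$. We identify $\lf(M)$ with $\R^V$ by restriction to $V$, and $\la\cdot,\cdot\ra$ is the standard inner product.

Here is the plan. To each probability vector $w$ on a set of edges we attach a Laplacian $L$ and a decomposition $L^{-1}=\sum_s g_s\otimes g_s$ with $O(n)$ terms. The vectors $Lg_s$ and the functionals $g_s$ give a redundant expansion in $\lf(M)$, whose $w$-average cost is $O(\lambda)$. Adding coordinates turns this expansion into a basis. Everything depends continuously on $w$, so a fixed point argument converts the average bound into a bound for each edge.

\subsection{Extra coordinates can be added}

We shall prove the following proposition.

\begin{proposition}\label{P:stable}
There is an integer $b\le36n$ such that
\[
d_{BM}(\lf(M)\oplus_1\ell_1^b,\ \ell_1^{n+b})\le C\lambda.
\]
\end{proposition}

\begin{lemma}\label{L:half}
There is a subset $M_1\subset M$, consisting of $O$ and $n_1\le n/2$ other points, such that $d_{BM}(\lf(M),\lf(M_1)\oplus_1\ell_1^{n-n_1})\le5$.
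\end{lemma}

\begin{proof}
A minimum spanning tree of $M$ joins every point to one of its nearest neighbors. Color this tree properly with two colors. Let $M_1$ consist of $O$ and a color class containing at most $n/2$ points of $V$. Each $y\notin M_1$ has a nearest neighbor $\pi(y)\in M_1$. Let $\pi$ be the identity on $M_1$, and put $r(y)=d(y,\pi(y))$. Then $r(y)\le d(x,y)$ whenever $x\ne y$.

Consider the map $\zeta\mapsto(\pi_*\zeta,(r(y)\zeta(y))_{y\notin M_1})$, where $\pi_*$ is the push-forward. The image of $\1_x-\1_y$ has norm at most $d(\pi(x),\pi(y))+r(x)+r(y)\le5d(x,y)$. The inverse map $(\zeta,a)\mapsto\zeta+\sum_{y\notin M_1} a_y(\1_y-\1_{\pi(y)})/r(y)$ has norm at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:local} from Proposition \ref{P:stable}]
Apply Lemma \ref{L:half} six times, stopping if only $O$ remains. This shows that $\lf(M)$ is $5^6$-isomorphic to $\lf(M')\oplus_1\ell_1^{n-n'}$, where $M'$ consists of $O$ and $n'\le n/64$ other points. If $n'=0$, we are done. Otherwise Proposition \ref{P:stable} applies to the $K$-sparse space $M'$, and the summand $\ell_1^{n-n'}$ is large enough because $36n'\le n-n'$.
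\end{proof}

\subsection{A graph, a tree and its levels}

The objects of this subsection depend only on $M$ and $K$. Put
\[
\rho(x)=\frac{d(x,O)}{8\sqrt\lambda}\qquad(x\in V).
\]
This function is $1$-Lipschitz. We define a set $E$ of edges $e$ with lengths $l_e$.
\begin{itemize}
\item The \emph{inner edges} are the pairs $xy$ of distinct points of $V$ with $d(x,y)\le\min\{\rho(x),\rho(y)\}$. Their length is $l_{xy}=d(x,y)$.
\item The \emph{ground edges} are all pairs $xO$ with $x\in V$. Their length is $l_{xO}=\rho(x)$.
\end{itemize}
For $e=xy$ we write $|\nabla_ef|=|f(x)-f(y)|$.

In a tree rooted at $O$, let $p(x)$ be the parent of $x$. Let $T_x$ consist of $x$ and its descendants, and put $n_x=|T_x|$.

\begin{lemma}\label{L:tree}
There are a spanning tree of $(M,E)$ rooted at $O$ and numbers $R_x>0$, $x\in V$, such that:
\begin{enumerate}
\item[{\rm(T1)}] $l_{xp(x)}\le R_x$;
\item[{\rm(T2)}] if $p(x)\ne O$, then $R_{p(x)}\ge2R_x$ and $n_{p(x)}\ge2n_x$;
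\item[{\rm(T3)}] $\rho(x)>R_x/2$, and $d(x,y)>\min\{R_x,R_y\}/2$ for distinct $x,y\in V$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed in stages indexed by consecutive integers $i$. At the first stage, $2^i$ is smaller than all values of $\rho$ and all nonzero distances.

At stage $i$ consider the points of $V$ that have no parent yet. Those with $\rho(x)\le2^i$ receive the parent $O$. Scan the others in nonincreasing order of the number of descendants they had at the start of the stage. If a point lies within distance $2^i$ of a point retained earlier in this scan, it receives such a point as its parent. Otherwise it is retained. Put $R_x=2^i$ if $x$ receives its parent at stage $i$.

Each pair $xp(x)$ is an edge satisfying (T1). If $p(x)\ne O$, then $p(x)$ is retained at the stage when $x$ is attached to it, and it started that stage with at least as many descendants as $x$. The point $x$ gains no descendants at that stage or later. This gives (T2). Finally, the points retained at stage $i-1$ have $\rho>2^{i-1}$ and mutual distances greater than $2^{i-1}$, which gives (T3).
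\end{proof}

For each \emph{level} $j\in\Z$ put
\[
V_j=\{x\in V:\ n_x^3R_x>2^{-j}\}.
\]
These sets increase from $\emptyset$ to $V$, and $p(V_j)\subset V_j\cup\{O\}$. For $x\in V_j\cup\{O\}$, the \emph{cell} $U_j(x)$ is the set of $y\in V$ for which $x$ is the first point of $V_j\cup\{O\}$ on the tree path from $y$ to $O$. Points $z\in V\setminus V_j$ have $R_z\le2^{-j}$. So by (T1) and (T2), the tree path from $y\in U_j(x)$ to $x$ has length at most $2\cdot2^{-j}$.

Call $x\in V_j$ \emph{isolated at level $j$} if $R_x>20\cdot2^{-j}$ and $d(x,y)>5\cdot2^{-j}$ for all $y\in V_j\setminus\{x\}$. The other points of $V_j$ are \emph{busy at level $j$}. Let $b$ be the number of pairs $(x,j)$ such that $x$ is busy at level $j$.

\begin{lemma}\label{L:levels}
{\rm(a)} If $x$ is isolated at level $j$, then every edge with exactly one end in $U_j(x)$ has length at least $2^{-j}$.

{\rm(b)} Each $x\in V$ is busy at the first level $j$ with $x\in V_j$, and $b\le36n$.
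\end{lemma}

\begin{proof}
(a) Let $y\in U_j(x)$. By (T3), $\rho(y)\ge\rho(x)-2\cdot2^{-j}>8\cdot2^{-j}$, which settles the edge $yO$. If $z\in U_j(O)$, then $\rho(z)\le2\cdot2^{-j}$, so $d(y,z)>6\cdot2^{-j}$. If $z$ lies in the cell of another point of $V_j$, then $d(y,z)>(5-2-2)2^{-j}$.

(b) At the first level with $x\in V_j$ we have $R_x\le2\cdot2^{-j}$, so $x$ is busy.

Let $Y_j=\{x\in V_j:R_x\le20\cdot2^{-j}\}$. By (T3), the points of $V_j\setminus Y_j$ are more than $10\cdot2^{-j}$ apart. Hence a busy point outside $Y_j$ is within $5\cdot2^{-j}$ of a point of $Y_j$, and distinct such busy points give distinct points of $Y_j$. Thus $b\le2\sum_j|Y_j|$.

We have $x\in Y_j$ exactly when $R_x/20\le2^{-j}<n_x^3R_x$. This happens for at most $6+3\log_2n_x$ levels. By (T2), the sets $T_x$ with $2^i\le n_x<2^{i+1}$ are disjoint, so there are at most $2^{-i}n$ of them. Therefore $\sum_x\log_2n_x\le\sum_{i\ge0}(i+1)2^{-i}n=4n$, and $\sum_j|Y_j|\le18n$.
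\end{proof}

\subsection{The electrical network}

Fix a probability vector $w=(w_e)_{e\in E}$. We enlarge it in three steps, writing $m_i(x)=\sum_{e\ni x}w^i_e$ for $x\in V$.
\begin{itemize}
\item Put $w^0_e=w_e+1/|E|$.
\item Obtain $w^1$ from $w^0$ by adding $m_0(T_x)/n_x$ on each tree edge $xp(x)$.
\item Obtain $w^2$ from $w^1$ by adding $m_1(x)$ on each ground edge $xO$.
\end{itemize}
Define the \emph{conductances} $c_e=w_e^2/l_e^2>0$, where the superscript of $w$ is an index, and the \emph{masses} $m=m_2=2m_1$.

By (T2), the sum of $1/n_y$ along any path towards the root is at most $2$. Hence
\[
m_1(T_x)\le m_0(T_x)+2\sum_{y\in T_x}\frac{m_0(T_y)}{n_y}\le5m_0(T_x).
\]
Also $m_0(V)\le4$. We obtain:
\begin{enumerate}
\item[(N1)] $w_e\le c_el_e^2$, \quad $m(x)=\sum_{e\ni x}c_el_e^2$, \quad and $m(V)\le40$;
\item[(N2)] $m(x)\le2c_{xO}\,\rho(x)^2$;
\item[(N3)] $m(T_x)\le10\,n_x\,c_{xp(x)}\,l_{xp(x)}^2$.
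\end{enumerate}

Let $L$ be the positive definite matrix on $\R^V$ given by
\[
\la Lf,g\ra=\En(f,g)=\sum_{xy\in E}c_{xy}(f(x)-f(y))(g(x)-g(y)),
\]
and write $\En(f)=\En(f,f)$. A nonnegative function $\nu$ on $V$ is also regarded as a diagonal matrix, and $\|f\|_\nu^2=\sum_x\nu(x)f(x)^2$. The symbol $\preceq$ denotes the order of quadratic forms.

Let $\mu_i(x)=m(U_i(x))$ for $x\in V_i$, and $\mu_i(x)=0$ for $x\in V\setminus V_i$. Put
\[
\theta_j=\sum_{i\le j}4^i\mu_i,\qquad \omega_j=\theta_j+4^jm .
\]

\begin{lemma}\label{L:poincare}
For all $j\in\Z$, $q\ge1$ and $f\in\R^V$,
\begin{align}
\|f\|_{\omega_j}^2&\le23\big(q\,4^j\|f\|_m^2+q^{-4}\En(f)\big),\label{E:P1}\\
\|f\|_{\omega_j}^2&\le2000\big(\En(f)+\|f\|_{\theta_{j-1}}^2\big).\label{E:P2}
\end{align}
\end{lemma}

\begin{proof}
Fix a level $i$. Let $\mathcal R$ be the set of $z\in V\setminus V_i$ with $p(z)\in V_i\cup\{O\}$. The sets $T_z$, $z\in\mathcal R$, partition $V\setminus V_i$, and
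\begin{equation}\label{E:mu}
\|f\|_{\mu_i}^2=\sum_{x\in V_i}m(x)f(x)^2+\sum_{z\in\mathcal R}m(T_z)f(p(z))^2 .
\end{equation}
For $z\in\mathcal R$ let $\En_z=\sum_{v\in T_z}c_{vp(v)}|\nabla_{vp(v)}f|^2$, so that $\sum_z\En_z\le\En(f)$. The tree path from $y\in T_z$ to $p(z)$ has at most $n_z$ edges. By the Cauchy--Schwarz inequality, (N3), (T1), (T2) and $n_z^3R_z\le2^{-i}$,
\begin{equation}\label{E:sub}
\begin{split}
\sum_{y\in T_z}m(y)|f(y)-f(p(z))|^2&\le n_z\sum_{v\in T_z}m(T_v)|\nabla_{vp(v)}f|^2\\
&\le10n_z^2R_z^2\,\En_z\le10n_z^{-4}4^{-i}\En_z .
\end{split}
\end{equation}
Together with \eqref{E:mu}, this gives
\begin{equation}\label{E:P3}
\|f\|_m^2\le2\|f\|_{\mu_i}^2+20\cdot4^{-i}\En(f).
\end{equation}

Next we bound the last sum in \eqref{E:mu}. By (N3) and (N1), the points $z$ with $n_z\le q$ and a given parent $x\in V_i$ satisfy $\sum_z m(T_z)\le10q\,m(x)$. If $n_z>q$, then \eqref{E:sub} gives
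\[
m(T_z)f(p(z))^2\le2\sum_{y\in T_z}m(y)f(y)^2+20q^{-4}4^{-i}\En_z .
\]
Therefore $\|f\|_{\mu_i}^2\le11q\|f\|_m^2+20q^{-4}4^{-i}\En(f)$. Replace $q$ by $2^{j-i}q$, multiply by $4^i$ and sum over $i\le j$. The result is
\[
\|f\|_{\theta_j}^2\le22\big(q\,4^j\|f\|_m^2+q^{-4}\En(f)\big),
\]
which implies \eqref{E:P1}. By \eqref{E:P3} with $i=j-1$, we have $4^j\|f\|_m^2\le8\|f\|_{\theta_{j-1}}^2+80\En(f)$. Inserting this in \eqref{E:P1} with $q=1$ proves \eqref{E:P2}.
\end{proof}

\subsection{An entropy estimate}

This subsection contains the only use of sparseness in the proof of Proposition \ref{P:stable}. Define the seminorm
\[
\No(f)=\sum_{e\text{ inner}}c_el_e|\nabla_ef|.
\]
The operators $P_\tau=\exp(-\tau m^{-1}L)$, $\tau\ge0$, preserve positivity and are self-adjoint with respect to $\|\cdot\|_m$. Put
\[
u^x_\tau=P_\tau(\1_x/m(x)),\qquad \phi_\tau(x)=\No(u_\tau^x).
\]
Then $u^x_\tau(y)=u^y_\tau(x)\ge0$. The total mass $\sum_ym(y)u_\tau^x(y)$ starts at $1$ and has derivative $-\sum_yc_{yO}u^x_\tau(y)$. Hence
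\begin{equation}\label{E:mass}
\sum_ym(y)u_\tau^x(y)\le1,\qquad\int_0^\infty\sum_yc_{yO}u^x_\tau(y)\,d\tau\le1 .
\end{equation}

\begin{lemma}\label{L:entropy}
$\displaystyle\int_0^\infty\|\phi_\tau\|_m^2\,d\tau\le24\lambda\,m(V)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a weight.} Give an inner edge $yz$ the \emph{size} $d(y,z)/\max\{\rho(y),\rho(z)\}$, which is at most $1$. Let $D(x,y)\in[0,\infty]$ be the least total size of a path of inner edges from $x$ to $y$.

Consider a path from $x$ of size at most $2\sqrt\lambda$ and of length $S$. Along it $\rho\le\rho(x)+S/(8\sqrt\lambda)$. Thus $S\le d(x,O)/4+S/4$, that is, $S\le d(x,O)/3$. By sparseness, such paths have at most $K$ possible endpoints.

A path of size less than $i\sqrt\lambda$ splits into at most $i$ paths of size at most $2\sqrt\lambda$: cut each time the current piece reaches size $\sqrt\lambda$. So at most $K^i$ points $y$ satisfy $D(x,y)<i\sqrt\lambda$. The symmetric function
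\[
W(x,y)=e^{-2\sqrt\lambda\,D(x,y)}+1/n
\]
therefore satisfies $\sum_yW(x,y)\le1+\sum_{i\ge1}K^iK^{-2(i-1)}\le2K$. Put $Z_x=\sum_ym(y)W(x,y)$. Then $\sum_xZ_x\le2K\,m(V)$.

\emph{Step 2: one starting point.} Fix $x$, and write $u=u^x_\tau$ and $\delta(y)=W(x,y)/Z_x$. Then $\sum_ym(y)\delta(y)=1$. For an inner edge $e=yz$,
\begin{equation}\label{E:ae}
a_e:=|\ln\delta(y)-\ln\delta(z)|\le2\sqrt\lambda\,l_e/\max\{\rho(y),\rho(z)\}.
\end{equation}
Define
\[
\Psi(\tau)=\sum_ym(y)\int_0^{u(y)}\ln\Big(1+\frac v{\delta(y)}\Big)dv\ge0 .
\]
Since $W(x,x)\ge1$, we have $\Psi(0)\le\ln(1+Z_x/m(x))$. Also $-\Psi'=\En(u,\ln(1+u/\delta))$, and the ground edges contribute nonnegative terms to this expression.

At each time, label the ends of every inner edge $e=yz$ so that $u(y)\ge u(z)$. The function $v\mapsto\ln(1+u(y)e^v)$ is convex. Its tangent line at $v=-\ln\delta(z)$ gives the first inequality below, and concavity of the logarithm gives the second:
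\begin{align*}
\ln\Big(1+\frac{u(y)}{\delta(y)}\Big)&\ge\ln\Big(1+\frac{u(y)}{\delta(z)}\Big)-\frac{a_eu(y)}{u(y)+\delta(z)}\\
&\ge\ln\Big(1+\frac{u(z)}{\delta(z)}\Big)+\frac{|\nabla_eu|-a_eu(y)}{u(y)+\delta(z)} .
\end{align*}
So the contribution of $e$ to $-\Psi'$ is at least
\[
c_e\frac{|\nabla_eu|^2-a_eu(y)|\nabla_eu|}{u(y)+\delta(z)}\ge\frac{c_e|\nabla_eu|^2}{2(u(y)+\delta(z))}-\frac{c_ea_e^2u(y)}2 .
\]
Put $J=\sum_{e\text{ inner}}c_e|\nabla_eu|^2/(u(y)+\delta(z))$. Summing over $e$ and using \eqref{E:ae}, (N1) and (N2), we get
\[
J\le-2\Psi'+4\lambda\sum_y\frac{m(y)u(y)}{\rho(y)^2}\le-2\Psi'+8\lambda\sum_yc_{yO}u(y).
\]
By the Cauchy--Schwarz inequality, (N1) and \eqref{E:mass},
\[
\phi_\tau(x)^2\le J\sum_{e\text{ inner}}c_el_e^2(u(y)+\delta(z))\le2J.
\]
Integrating and using \eqref{E:mass} again yields
\[
\int_0^\infty\phi_\tau(x)^2d\tau\le4\ln(1+Z_x/m(x))+16\lambda .
\]

\emph{Step 3: averaging.} Multiply by $m(x)$ and sum over $x$. By Jensen's inequality the total is at most $(4\ln(1+2K)+16\lambda)\,m(V)$. Finally, $1+2K\le K^2$.
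\end{proof}

We need this estimate for resolvents, with the weights $\omega_j$ in place of $m$. Put
\[
F_j(x)=\No\big((L+4^jm)^{-1}\1_x\big).
\]

\begin{lemma}\label{L:resolvent}
$\sum_{j\in\Z}\|F_j\|_{\omega_j}^2\le C\lambda$.
\end{lemma}

\begin{proof}
Write $t=4^j$. We have $(L+tm)^{-1}\1_x=\int_0^\infty e^{-t\tau}u^x_\tau\,d\tau$. The identity $u^x_{2\tau}=\sum_yu^x_\tau(y)m(y)u^y_\tau$ gives $\phi_{2\tau}\le P_\tau\phi_\tau$. Hence, pointwise,
\[
0\le F_j\le2\int_0^\infty e^{-2t\tau}P_\tau\phi_\tau\,d\tau .
\]
By the spectral theorem, $\|P_\tau f\|_m\le\|f\|_m$ and $\En(P_\tau f)\le\|f\|_m^2/\tau$. Apply \eqref{E:P1} with $q=\max\{1,(t\tau)^{-1/4}\}$. Since $q^{-4}/\tau\le t$, we get $\|P_\tau\phi_\tau\|_{\omega_j}^2\le46qt\|\phi_\tau\|_m^2$. With $\eta(v)=e^{-2v}\max\{1,v^{-1/8}\}$, it follows that
\[
\|F_j\|_{\omega_j}\le C\sqrt t\int_0^\infty\eta(t\tau)\|\phi_\tau\|_m\,d\tau .
\]
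We have $\int_0^\infty\eta(t\tau)(t\tau)^{-1/2}d\tau\le C/t$. So the Cauchy--Schwarz inequality gives
\[
\|F_j\|_{\omega_j}^2\le C\int_0^\infty\eta(4^j\tau)(4^j\tau)^{1/2}\|\phi_\tau\|_m^2\,d\tau .
\]
The sum $\sum_j\eta(4^j\tau)(4^j\tau)^{1/2}$ is bounded uniformly in $\tau$. Now apply Lemma \ref{L:entropy} and (N1).
\end{proof}

\subsection{Grounding the vertices step by step}

For $\kappa\in[0,\infty]^V$, let $G_\kappa$ be the inverse of the principal submatrix of $L+\kappa$ on $\{x:\kappa(x)<\infty\}$, extended by zeros. That submatrix is positive definite and has nonpositive off-diagonal entries. Therefore $G_\kappa$ is positive semidefinite and has nonnegative entries.

Suppose that one finite coordinate $\kappa(x)$ is increased by $\Delta\in(0,\infty]$. Then $G_\kappa$ is replaced by $G_\kappa-g\otimes g$, where
\begin{equation}\label{E:update}
g=\alpha\,G_\kappa\1_x,\qquad\alpha=\big(\Delta^{-1}+G_\kappa(x,x)\big)^{-1/2}.
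\end{equation}
This is the Sherman--Morrison formula, or the Schur complement formula if $\Delta=\infty$. In particular, $G_\kappa$ decreases in the order $\preceq$ as $\kappa$ increases.

Define $\kappa_j\in[0,\infty]^V$ as follows. If $x\notin V_j$, put $\kappa_j(x)=0$. If $x\in V_j$, put $\kappa_j(x)=\theta_{j'}(x)$, where $j'$ is the first level $j'\ge j$ at which $x$ is busy. If there is no such level, put $\kappa_j(x)=\infty$. Then $\kappa_j$ increases with $j$ from $0$ to $\infty$, and
\begin{equation}\label{E:kappa}
\kappa_j\ge\theta_j,\qquad\kappa_j(x)=\theta_j(x)\ \text{ if $x$ is busy at level $j$}.
\end{equation}
If $x$ is busy exactly at the levels $j_1<\dots<j_r$, then Lemma \ref{L:levels}(b) shows that $\kappa_j(x)\neq\kappa_{j-1}(x)$ exactly for $j=j_1,\,j_1+1,\,j_2+1,\dots,j_r+1$. Only the last of these $r+1$ increments is infinite.

Pass from $\kappa_{j-1}$ to $\kappa_j$ by changing one coordinate at a time, in a fixed order of $V$. Call these the \emph{steps of level $j$}. Altogether there are $N=n+b$ steps, which we number $s=1,\dots,N$. Step $s$ increases the coordinate $x_s$ by $\Delta_s$ and produces $g_s\ge0$ and $\alpha_s>0$ by \eqref{E:update}. Let $G_s$ be the matrix $G_\kappa$ after step $s$. Since $G_0=L^{-1}$ and $G_N=0$,
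\begin{equation}\label{E:resol}
G_i=\sum_{s>i}g_s\otimes g_s\quad(0\le i\le N),\qquad L^{-1}=\sum_{s=1}^Ng_s\otimes g_s .
\end{equation}
The set $I=\{s:\Delta_s<\infty\}$ has $b$ elements. Neither $I$ nor the sequence $(x_s)$ depends on $w$. Consequently the vectors $g_s$, and the numbers $\alpha_s$ and $\Delta_i$ $(i\in I)$, depend continuously on $w$.

Put $\nu(y)=c_{yO}\,d(y,O)$ and
\[
\beta_s=\No(g_s)+\la\nu,g_s\ra>0 .
\]
As an element of $\lf(M)$, $Lg$ equals $\sum_{xy\in E}c_{xy}(g(x)-g(y))(\1_x-\1_y)$. This, (N1) and the inequality $\rho(y)\le d(y,O)$ give
\begin{equation}\label{E:beta}
\|Lg_s\|_{\lf(M)}\le\beta_s,\qquad\sum_{e\in E}\frac{w_e}{l_e}|\nabla_eg_s|\le\beta_s .
\end{equation}

\begin{lemma}\label{L:cost}
$\sum_{s=1}^N\beta_s^2\le C\lambda$.
\end{lemma}

\begin{proof}
The matrix $L$ dominates the diagonal matrix $(c_{yO})_{y\in V}$. By \eqref{E:resol} and (N1),
\[
\sum_s\la\nu,g_s\ra^2=\la\nu,L^{-1}\nu\ra\le\sum_yc_{yO}\,d(y,O)^2\le64\lambda\,m(V).
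\]
By Lemma \ref{L:resolvent}, it now suffices to show that for each $j$,
\begin{equation}\label{E:level}
\sum_{s\text{ of level }j}\No(g_s)^2\le C\|F_j\|_{\omega_j}^2 .
\end{equation}

Write $F=F_j$. Consider a step $s$ of level $j$, and let $g=g_s$ and $x=x_s\in V_j$. Let $\kappa\le\kappa_j$ be the vector before this step. If $\kappa(y)<\infty$, then
\[
Lg(y)=\alpha_s\1_x(y)-\kappa(y)g(y).
\]
If $\kappa(y)=\infty$, then $g(y)=0$, and $Lg(y)\le0$ because $g\ge0$. Thus $Lg$ vanishes outside $V_j$ and is nonpositive outside $\{x\}$. Moreover,
\[
\En(g)=\la Lg,g\ra\le\alpha_sg(x)=\alpha_s^2G_\kappa(x,x)\le1.
\]

If $y$ is busy at level $j$, then \eqref{E:kappa} and $\alpha_s\le\sqrt{\Delta_s}$ give
\begin{equation}\label{E:busy}
|Lg(y)|\le\theta_j(y)g(y)+\sqrt{\theta_j(y)}\,\1_x(y).
\end{equation}

If $y$ is isolated at level $j$, let $\chi_y$ be the indicator of $U_j(y)$. By Lemma \ref{L:levels}(a) and (N1),
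\[
\En(\chi_y)\le4^jm(U_j(y))\le\theta_j(y).
\]
The only point of $V_j$ in $U_j(y)$ is $y$, so $Lg(y)=\En(\chi_y,g)$. In particular, $Lg(y)\le\sqrt{\theta_j(y)}$. Since $Lg(y)$ can be positive only for $y=x$,
\begin{equation}\label{E:iso}
|Lg(y)|\le-\En(\chi_y,g)+2\sqrt{\theta_j(y)}\,\1_x(y).
\end{equation}
Put $\psi=\sum_{y\text{ isolated}}F(y)\chi_y$. This function does not depend on the step. The cells are disjoint and $F\ge0$, so
\begin{equation}\label{E:psi}
\En(\psi)\le\sum_{y\text{ isolated}}F(y)^2\En(\chi_y)\le\|F\|_{\omega_j}^2 .
\end{equation}

Now write $g=(L+4^jm)^{-1}(Lg+4^jmg)$. The triangle inequality for $\No$, together with \eqref{E:busy} and \eqref{E:iso}, yields
\begin{align*}
\No(g_s)&\le\sum_yF(y)\big(|Lg_s(y)|+4^jm(y)g_s(y)\big)\\
&\le2\sqrt{\theta_j(x_s)}\,F(x_s)+\la\omega_jF,g_s\ra-\la L\psi,g_s\ra .
\end{align*}
We sum the squares of the three terms over the steps of level $j$. The points $x_s$ are distinct, so the first term contributes at most $4\|F\|_{\omega_j}^2$. By \eqref{E:kappa},
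\[
\sum_{s\text{ of level }j}g_s\otimes g_s\preceq G_{\kappa_{j-1}}\preceq(L+\theta_{j-1})^{-1}.
\]
By \eqref{E:P2}, the last matrix is $\preceq2000\,\omega_j^{-1}$. So the second term contributes at most $2000\|F\|_{\omega_j}^2$. The same matrix is $\preceq L^{-1}$, so the third term contributes at most $\En(\psi)$. With \eqref{E:psi}, this proves \eqref{E:level}.
\end{proof}

\subsection{Completion to a basis}

The $N$ vectors $Lg_s$ span a space of dimension $n$. We now supply the missing $b$ coordinates. For $i\in I$ define $\xi_i\in\R^N$ by
\[
\xi_i(s)=\begin{cases}0,&s<i,\\ \alpha_i/\sqrt{\Delta_i},&s=i,\\ -\sqrt{\Delta_i}\,g_s(x_i),&s>i.\end{cases}
\]
Let $\Xi$ be the $b\times N$ matrix with entries $|\xi_i(s)|$.

\begin{lemma}\label{L:complete}
The vectors $\xi_i$, $i\in I$, are orthonormal, and $\sum_s\xi_i(s)g_s=0$ for each $i\in I$. Moreover, $\|\Xi\|_{2\to2}\le3$.
\end{lemma}

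\begin{proof}
Let $a=G_{i-1}(x_i,x_i)$, so that $\alpha_i^{-2}=\Delta_i^{-1}+a$ and $g_i(x_i)=\alpha_ia$. By \eqref{E:update},
\[
G_i\1_{x_i}=(\alpha_i^{-1}-\alpha_ia)g_i=(\alpha_i/\Delta_i)g_i .
\]
Using \eqref{E:resol}, we get
\begin{align*}
\sum_s\xi_i(s)g_s&=(\alpha_i/\sqrt{\Delta_i})g_i-\sqrt{\Delta_i}\,G_i\1_{x_i}=0,\\
\|\xi_i\|_2^2&=\alpha_i^2/\Delta_i+\Delta_iG_i(x_i,x_i)=\alpha_i^2(\Delta_i^{-1}+a)=1 .
\end{align*}
If $i<i'$, then $\xi_{i'}$ is supported on $\{s>i\}$. Hence $\la\xi_i,\xi_{i'}\ra=-\sqrt{\Delta_i}\sum_s\xi_{i'}(s)g_s(x_i)=0$.

Thus the matrix $(\xi_i(s))$ has norm at most $1$. Its entries with $s=i$ lie in $(0,1]$, and all its other entries are nonpositive. So $\Xi$ equals twice its diagonal part minus the matrix itself, and $\|\Xi\|_{2\to2}\le3$.
\end{proof}

\subsection{Putting the pieces together}

\begin{proof}[Proof of Proposition \ref{P:stable}]
By Lemma \ref{L:levels}, $b\le36n$. Let $X=\lf(M)\oplus_1\ell_1(I)$, a space of dimension $N$.

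\emph{An isomorphism for each $w$.} Let $\beta=(\beta_s)\in\R^N$, and put
\[
a=(18\,\Id-\Xi\Xi^T)^{-1}\Xi\beta\in\R^I,\qquad\sigma=\beta+\Xi^Ta\in\R^N .
\]
Since $\|\Xi\Xi^T\|_{2\to2}\le9$, the Neumann series shows that all $a_i$ are positive and that $\|a\|_2\le\|\beta\|_2/3$. Hence all $\sigma_s$ are positive, and
\begin{equation}\label{E:sigma}
\|\sigma\|_2\le2\|\beta\|_2,\qquad\Xi\sigma=18a .
\end{equation}
Define $z_s\in X$ and $z_s^*\in X^*$ by
\[
z_s=\big(Lg_s,\,(a_i\xi_i(s))_{i\in I}\big),\qquad z_s^*(\zeta,v)=\la g_s,\zeta\ra+\sum_{i\in I}\frac{\xi_i(s)v_i}{a_i}.
\]
By \eqref{E:resol} and Lemma \ref{L:complete}, $\sum_sz_s^*(z)z_s=z$ for all $z\in X$. By \eqref{E:beta}, $\|z_s\|\le\sigma_s$.

Let $A:\ell_1^N\to X$ send the $s$-th unit vector to $z_s/\sigma_s$, and let $Bz=(\sigma_sz_s^*(z))_{s=1}^N$. Then $\|A\|\le1$ and $AB=\Id$. The dimensions agree, so $B=A^{-1}$. By \eqref{E:sigma}, $B$ maps each unit vector of $\ell_1(I)$ to a vector of norm $18$.

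For an edge $e=xy$ put
\[
S_e(w)=\frac{\|B(\1_x-\1_y,0)\|_1}{l_e}=\frac1{l_e}\sum_s\sigma_s|\nabla_eg_s| .
\]
Each $S_e$ is a continuous function of $w$. By \eqref{E:beta}, \eqref{E:sigma} and Lemma \ref{L:cost}, there is a number $\Lambda=C\lambda$, independent of $w$, such that
\begin{equation}\label{E:avg}
\sum_{e\in E}w_eS_e(w)\le\sum_s\sigma_s\beta_s\le2\|\beta\|_2^2\le\Lambda .
\end{equation}

\emph{The choice of $w$.} We use Nash's fixed point map \cite{Nas51}. Let $h_e(w)=\max\{S_e(w)-\Lambda,0\}$. By Brouwer's theorem, the map
\[
w\mapsto\frac{w+h(w)}{1+\|h(w)\|_1}
\]
of the simplex of probability vectors has a fixed point $w$. At this point $h(w)=\|h(w)\|_1\,w$. If $h(w)\ne0$, then $S_e(w)>\Lambda$ whenever $w_e>0$, contradicting \eqref{E:avg}. Therefore $S_e(w)\le\Lambda$ for every $e\in E$.

\emph{The norm of $B$.} Use this $w$. If $xy\in E$, then
\[
\|B(\1_x-\1_y,0)\|_1\le\Lambda l_{xy}\le\Lambda d(x,y).
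\]
Any other pair of distinct points lies in $V$ and satisfies $d(x,y)>\min\{\rho(x),\rho(y)\}$. Since $\rho$ is $1$-Lipschitz, the two ground edges give
\[
\|B(\1_x-\1_y,0)\|_1\le\Lambda(\rho(x)+\rho(y))\le3\Lambda d(x,y).
\]
Thus $\|A\|\|A^{-1}\|\le\max\{3\Lambda,18\}\le C\lambda$.
\end{proof}

This completes the proofs of Theorems \ref{T:local} and \ref{T:main}.

\section{Consequences for recursive families of graphs}\label{S:cons}

Let $\Gamma$ be a finite simple connected directed graph with two distinguished vertices, the bottom and the top. Assume that $\Gamma$ is not a path and that every edge lies on a directed geodesic from the bottom to the top. Put $\Gamma_1=\Gamma$, and obtain $\Gamma_{r+1}$ by replacing each edge of $\Gamma_r$ with a copy of $\Gamma$. Give $\Gamma_r$ its undirected graph distance, and let $n_r$ be its number of vertices. Then $\ln n_r$ is of order $r$.

These families include all those of \cite[Theorem 4.2]{DKO20}, where a lower bound of order $r/\ln r$ is proved for the distance to $\ell_1^{n_r-1}$. Gartland and Ostrovskii \cite[Theorem 1.2]{GO26} showed that every embedding of $\lf(\Gamma_r)$ into $L_1$ has distortion at least $c_\Gamma\ln n_r$, with $c_\Gamma>0$ depending only on $\Gamma$. Corollary \ref{C:main} supplies the matching upper bound.

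\begin{corollary}
For every such $\Gamma$ and all $r\ge1$,
\[
c_\Gamma\ln n_r\le d_{BM}(\lf(\Gamma_r),\ell_1^{n_r-1})\le C\ln n_r .
\]
\end{corollary}

The upper bounds for Laakso graphs in \cite{MT25} use \emph{stochastic} bases, whose partial sum projections are induced by random retractions onto subsets. Our construction does not ensure this property, because it mixes the flows $Lg_s$ with the coordinates provided by Lemma \ref{L:half}.

\begin{problem}
Does every $n$-point metric space admit a stochastic basis of $\lf(M)$ which, after normalization, is $C\ln n$-equivalent to the unit vector basis of $\ell_1^{n-1}$?
\end{problem}

Theorem \ref{T:main}(b) concerns the factorization constant. It shows that the product of the isomorphism constant and the projection constant is at least logarithmic, and it leaves the following question open.

\begin{problem}
For $|M|=n$, how close to $\ell_1^k$ can a subspace of $\lf(M)$ of dimension $k=\lfloor(1-\ep)n\rfloor$ always be chosen, if no complementation is required?
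\end{problem}

\begin{thebibliography}{99}
\small

\bibitem{ABN07} I.~Abraham, Y.~Bartal, O.~Neiman, Local embeddings of metric spaces, \emph{Proc. 39th ACM Symposium on Theory of Computing} (2007), 631--640.

\bibitem{AM26} R.\,J.~Aliaga, R.~Medina, Nagata dimension, separation modulus and stochastic embeddings into trees, arXiv:2611.15672.

\bibitem{BDKY15} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, A.~Yadin, Disorder, entropy and harmonic functions, \emph{Ann. Probab.} {\bf 43} (2015), 2332--2373.

\bibitem{Cha02} M.~Charikar, Similarity estimation techniques from rounding algorithms, \emph{Proc. 34th ACM Symposium on Theory of Computing} (2002), 380--388.

\bibitem{Dav87} E.\,B.~Davies, Explicit constants for Gaussian upper bounds on heat kernels, \emph{Amer. J. Math.} {\bf 109} (1987), 319--333.

\bibitem{DKO20} S.\,J.~Dilworth, D.~Kutzarova, M.\,I.~Ostrovskii, Lipschitz-free spaces on finite metric spaces, \emph{Canad. J. Math.} {\bf 72} (2020), 774--804. Statement numbers refer to the arXiv version of July 2018.

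\bibitem{DKO21} S.\,J.~Dilworth, D.~Kutzarova, M.\,I.~Ostrovskii, Analysis on Laakso graphs with application to the structure of transportation cost spaces, \emph{Positivity} {\bf 25} (2021), 1403--1435.

\bibitem{FRT04} J.~Fakcharoenphol, S.~Rao, K.~Talwar, A tight bound on approximating arbitrary metrics by tree metrics, \emph{J. Comput. System Sci.} {\bf 69} (2004), 485--497.

\bibitem{FNY26} O.~Friedland, A.~Naor, P.~Youssef, On the Banach--Mazur radius of $\ell_\infty^n$, arXiv:2608.21112.

\bibitem{GO26} C.~Gartland, M.~Ostrovskii, Lower estimates for $L_1$-distortion of transportation cost spaces, arXiv:2602.14852.

\bibitem{GHRSS23} G.~Goranci, M.~Henzinger, H.~R\"acke, S.~Sachdeva, A.\,R.~Sricharan, Electrical flows for polylogarithmic competitive oblivious routing, arXiv:2303.02491.

\bibitem{GNS26} O.~Gurel-Gurevich, A.~Nachmias, S.~Sachdeva, A tight bound on localization of electrical flows, preprint, 2026. Cited from memory, for attribution only.

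\bibitem{IT03} P.~Indyk, N.~Thaper, Fast image retrieval via embeddings, \emph{3rd International Workshop on Statistical and Computational Theories of Vision} (2003).

\bibitem{Kai68} T.~Kailath, An innovations approach to least-squares estimation, Part I, \emph{IEEE Trans. Automat. Control} {\bf 13} (1968), 646--655.

\bibitem{KMO20} S.\,S.~Khan, M.~Mim, M.\,I.~Ostrovskii, Isometric copies of $\ell_\infty^n$ and $\ell_1^n$ in transportation cost spaces on finite metric spaces, in: \emph{The Mathematical Legacy of Victor Lomonosov}, De Gruyter, 2020; arXiv:1907.01155.

\bibitem{LLR95} N.~Linial, E.~London, Y.~Rabinovich, The geometry of graphs and some of its algorithmic applications, \emph{Combinatorica} {\bf 15} (1995), 215--245.

\bibitem{MT25} R.~Medina, G.~Tresch, Transportation cost spaces and stochastic trees, arXiv:2501.08656.

\bibitem{Nas51} J.~Nash, Non-cooperative games, \emph{Ann. of Math.} {\bf 54} (1951), 286--295.

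\bibitem{SRS18} A.~Schild, S.~Rao, N.~Srivastava, Localization of electrical flows, \emph{Proc. 29th ACM--SIAM Symposium on Discrete Algorithms} (2018); arXiv:1708.01632.

\bibitem{Wea18} N.~Weaver, \emph{Lipschitz Algebras}, second edition, World Scientific, 2018.

\end{thebibliography}

\end{document}
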